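\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}
\newtheorem*{journe}{Journ\'e's Lemma}
\newtheorem*{normal}{Normal Form Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title[When periodic data fail to determine the smooth structure]{When periodic data fail to determine an Anosov diffeomorphism up to smooth conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider smooth Anosov diffeomorphisms near a hyperbolic automorphism of $\T^d$ with simple real spectrum, which may be reducible. We prove that a conjugacy preserving periodic data is $C^\infty$ unless one of the Lyapunov exponents is the same on all periodic orbits. In dimension four we find the exceptions to $C^1$ rigidity exactly: if the conjugacy is not $C^1$, then one of the two diffeomorphisms is a skew product of de la Llave type. This proves a conjecture of Gogolev for smooth diffeomorphisms.
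\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ be Anosov diffeomorphisms and let $h$ be a homeomorphism with $h\circ f=g\circ h$. We say that $f$ and $g$ have the same \emph{periodic data} if, at all corresponding periodic points, the eigenvalues of the return maps have the same moduli. This is necessary for $h$ to be $C^1$. When is it sufficient?

On $\T^2$ it always is \cite{LMM,L}. Gogolev and Guysinsky \cite{GG} obtained a $C^{1+\nu}$ conjugacy on $\T^3$ near automorphisms with real spectrum; the local problem for complex spectrum was completed in \cite{GRH,MP}. On $\T^4$ de la Llave \cite{L} found that the maps
\begin{equation}\label{dll}
(x,y)\mapsto (Ax,\;By+p(x)),\qquad x,y\in\T^2,
\end{equation}
where $A$ and $B$ are hyperbolic and $A$ expands more than $B$, all have the same periodic data but are in general only H\"older conjugate.

Later work has mostly kept away from these examples. One way is to assume that the linear part is irreducible. Gogolev \cite{G1} then obtained a $C^{1+\nu}$ conjugacy for simple real spectrum, assuming transitivity of intermediate foliations. Much more is known if one of the two maps is linear \cite{GKS,G2,DG,KSW,W}. The other way is to assume genericity \cite{GRH,GL}.

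Neither approach describes the diffeomorphisms for which rigidity fails. The class of maps with the periodic data of a linear example \eqref{dll} was described in \cite{G1}. For nonlinear data Gogolev conjectured that a diffeomorphism near \eqref{dll} is locally rigid as soon as its center foliation is not $C^1$. The conjecture is recorded by Gogolev and Leguil \cite{GL}, who prove local rigidity on an open dense set.

We show in every dimension that failure of rigidity forces a constant exponent. In dimension four we show that failure of $C^1$ rigidity forces the skew product structure itself.

\section{Formulation of the main results}

Let $L$ be a hyperbolic automorphism of $\T^d$ whose eigenvalues are real and have distinct moduli $e^{\ell_1}<\dots<e^{\ell_d}$. Fix $\eps>0$, sufficiently small in terms of $L$. We call a $C^\infty$ diffeomorphism $f$ \emph{narrow} if it is topologically conjugate to $L$ and the tangent bundle splits into $d$ continuous invariant line bundles such that, in some continuous metric, the norm of $Df$ on the $i$-th one lies between $e^{\ell_i-\eps}$ and $e^{\ell_i+\eps}$. This is a $C^1$-open condition. It holds for $L$, and for every map \eqref{dll} with linear part $L$.

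\begin{theorem}\label{t1}
Let $f$ and $g$ be narrow and let $h$ be a conjugacy that preserves periodic data. Then $h$ is a $C^\infty$ diffeomorphism, unless for some $i$ the $i$-th exponent of every periodic orbit equals $\ell_i$ and the $i$-th eigenline of $L$ is not dense in $\T^d$.
\end{theorem}

\begin{remark}
Thus $f$ is rigid whenever each exponent takes two different values on periodic orbits. This explicit condition is $C^1$-open and $C^\infty$-dense, also among volume preserving maps. The examples \eqref{dll} show that the exception cannot be removed.
\end{remark}

Now let $d=4$ and let $L$ be reducible. Its exponents are $\pm\la_1,\pm\la_2$ with $0<\la_1<\la_2$, and the two weak eigenlines span a subtorus $T\subset\T^4$. The conjugacy with $L$ carries the translations by $T$ to a continuous action on the phase space of a narrow map. Its orbits form the \emph{center foliation}. We call the map a \emph{de la Llave skew product} if this action is smooth. Locally over the base such a map has the form \eqref{dll}, with $A$ replaced by a nonlinear Anosov diffeomorphism.

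\begin{theorem}\label{t2}
Let $f$ and $g$ be narrow diffeomorphisms of $\T^4$, with $L$ reducible, and let $h$ be a conjugacy that preserves periodic data. Then $h$ is $C^{1+\nu}$ for some $\nu>0$, unless at least one of $f$, $g$ is a de la Llave skew product. In the latter case both center foliations are $C^1$ and both weak exponents are constant.

Conversely, every narrow de la Llave skew product has arbitrarily $C^\infty$-small perturbations with the same periodic data for which the conjugacy is not Lipschitz.
\end{theorem}

Call a narrow $f$ \emph{$C^1$ rigid} if every conjugacy to a narrow $g$ that preserves periodic data is $C^1$.

\begin{corollary}
In the setting of Theorem~\ref{t2}, $f$ fails to be $C^1$ rigid if and only if it has the periodic data of a de la Llave skew product. In particular $f$ is $C^1$ rigid if its center foliation is not $C^1$.
\end{corollary}

\begin{remark}
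The last sentence is Gogolev's conjecture in the smooth category. Near the maps \eqref{dll}, narrowness of $g$ follows from that of $f$ and the equality of periodic data; see \cite{GL}, which uses \cite{DG}. So the results also give, for smooth maps, the global and volume preserving statements asked for in (Q1) and (Q2) of \cite{GL}, on the explicit open dense set above.
\end{remark}

\section{Scheme of the proof}

Passing to squares, we assume that the eigenvalues of $L$ are positive. Using the conjugacies we identify both phase spaces with $\T^d$. Then $f=g=L$ as homeomorphisms, $h$ is the identity, and we are comparing two smooth structures. Sums such as $z+v$ refer to the linear structure. Stable and unstable leaves are cosets of the subspaces $V^s$ and $V^u$.

Let $0<\la_1<\dots<\la_k$ be the unstable exponents of $L$, with eigenlines $V_i$ and linear coordinates $x_i$. Let $E_i$ be the corresponding line bundles of $f$. We write $V_{\le i}$, $E_{>i}$ and so on for direct sums. The bundle $E_{>i}$ is tangent to a strong foliation $W_{>i}$, which is smooth inside unstable leaves.

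The letters $\nu$ and $c$, and the factor $C$ in $C\eps$, denote positive constants depending only on $L$. In particular the invariant bundles and the conjugacies are $\nu$-H\"older. Other constants may depend on $f$ and $g$.

\begin{lemma}\label{weak}
The cosets of $V_{\le i}$ form a foliation $W_{\le i}$ with $C^{1+\nu}$ leaves tangent to $E_{\le i}$.
\end{lemma}

By local product structure and iteration, $W_{\le i}$ and $W_{>i}$ have global product structure in each unstable leaf. Also $E_i$ integrates uniquely to $W_i=W_{\le i}\cap W_{\ge i}$. For $i>1$ the foliation $W_i$ need not be linear, and we do not know whether it is transitive on the closure of $V_i$.

We use two known results. Give the monomial $u^\alpha$ the \emph{weight} $\alpha\cdot\la=\sum\alpha_i\la_i$.

\begin{normal}[\cite{GK,KS}]
There is a continuous family of uniformly smooth coordinates $u^z\colon W^u(z)\to\R^k$, centered at $z$, in which $f$ and the changes of base point within a leaf have the form
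\[
u_j\mapsto a_ju_j+P_j(u_1,\dots,u_{j-1}),\qquad j=1,\dots,k,
\]
where $P_j$ is a polynomial of weight at most $\la_j$. The leaves of $W_{>i}$ are the level sets of $(u_1,\dots,u_i)$.
\end{normal}

The polynomials of weight at most $\la_j$ form an attracting invariant subspace for composition with $f^{-1}$, with a gap depending only on $L$. The usual argument shows that this subspace is $\nu$-H\"older in $z$, and we choose $u^z$ H\"older in $z$. We write $a_j(z)>0$ for the multiplier of $f$. Rescaling $u_j^z$ changes $\log a_j$ by a coboundary. The coordinate $u_j$ is an \emph{affine parameter} on the leaves of $W_j$.

\begin{journe}[\cite{J}]
A continuous map that is uniformly $C^r$ along two transverse continuous foliations with uniformly $C^r$ leaves is $C^r$. Here $r>1$ is not an integer, or $r=\infty$.
\end{journe}

For a H\"older function $\varphi$ and $v\in V^u$, $w\in V^s$, the \emph{temporal distance} is
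\[
\Delta_\varphi(z;v,w)=\sum_{n\in\Z}\bigl[\varphi(L^n(z+v+w))-\varphi(L^n(z+v))-\varphi(L^n(z+w))+\varphi(L^nz)\bigr].
\]
It is one of the cycle functionals of Katok and Kononenko \cite{KK}, and it depends only on the cohomology class of $\varphi$. For an invariant subspace $V$, let $T_V$ be its closure in $\T^d$.

\begin{lemma}\label{delta}
Let $V\subset V^u$ be invariant. If $\Delta_\varphi(z;v,w)=0$ for all $v\in V$ and all $z,w$, then $\varphi$ is cohomologous to a $T_V$-invariant function. If $V=V^u$, it is cohomologous to a constant.
\end{lemma}

We prove Theorem~\ref{t1} by induction on the following statement.

\smallskip
\noindent $(P_j)$\quad \emph{On every unstable leaf, the first $j$ normal coordinates of $g$ are obtained from those of $f$ by a map of the form in the Normal Form Theorem.}
\smallskip

Assume $(P_{j-1})$. Then $f$ and $g$ have the same foliations $W_{\ge j}$ and $W_j$.

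\begin{lemma}\label{affine}
Assume $(P_{j-1})$ and that the $j$-th unstable exponents of $f$ and $g$ agree on periodic orbits. After rescaling, $f$ and $g$ have the same multiplier $a_j$, and
\[
\psi^z=u_j^{g,z}-u_j^{f,z}
\]
is constant along $W_j$. The conjugacy is $C^{1+\nu}$ along $W_{\le j}$.
\end{lemma}

For $j=1$ on $\T^3$, Gogolev and Guysinsky prove this and then use density of the weak leaves to match the strong foliations \cite{GG}. The next lemma is our replacement for density. It turns invariance along $W_j$ into invariance along a linear foliation.

Let $\varphi\colon\T^d\to\R^m$ have some of the functions $\log a_i$ as components, and put $\hat f(z,\tau)=(fz,\tau+\varphi(z))$. Unstable leaves lift to \emph{horizontal} leaves, made of points whose backward $\hat f$-orbits are asymptotic. Stable leaves lift in the same way. The failure of a lifted $su$-quadrilateral to close is $\pm\Delta_\varphi$. We give the preimage of an unstable leaf the product smooth structure defined by the horizontal leaves.

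\begin{lemma}\label{key}
Let $j\le b\le k$ and let $\mathcal F$ be a family of functions on $\T^d\times\R^m$ with the following properties.
\begin{enumerate}
\item[(a)] It is invariant under $\hat f^{\pm1}$ and under translations in $\tau$.
\item[(b)] Each function is $\nu$-H\"older with constant $O(e^{C|\tau|})$, where $C$ depends only on $L$. It is $C^1$ on the preimages of leaves of $W_{\le b}$, with continuous differential.
\item[(c)] Each function is constant on horizontal lifts of $W_j$.
\item[(d)] At some point the differentials in $\tau$ span $(\R^m)^*$.
\end{enumerate}
Then the leaves of $W_j$ lie in cosets of an invariant subspace $V\subset V^u$ such that $\Delta_\varphi(z;v,w)=0$ for $v\in V$, and the functions of $\mathcal F$ are constant on horizontal lifts of these cosets.
\end{lemma}

\begin{lemma}\label{step}
Under the assumptions of Lemma~\ref{affine}, suppose that $(P_j)$ fails. Then $\log a_j$ is cohomologous to $\la_j$, and $V_j$ is not dense.
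\end{lemma}

Theorem~\ref{t1} follows. If the exception does not occur, we reach $(P_k)$, so $h^{\pm1}$ are uniformly smooth along unstable leaves. The same holds along stable leaves, and Journ\'e's Lemma applies.

We turn to dimension four. Denote the stable eigenlines by $V^s_1,V^s_2$, and the weak stable, strong stable and strong unstable foliations by $W^{ws},W^{ss},W^{uu}$. Each of $V_1$ and $V_1^s$ is dense in $T$.

Suppose that the weak unstable exponent of $f$ is constant. Lemma~\ref{affine} for the pair $L,f$ lets us take $a_1=e^{\la_1}$ and write
\begin{equation}\label{phi}
u_1^z(z+v)=x_1(v)+\Phi^f(z;x_2(v)),\qquad v\in V^u.
\end{equation}
The function $\Phi^f$ is invariant under translation of $z$ by $V_1$, hence by $T$. It is an additive cocycle along $V_2$, and
\begin{equation}\label{scale}
\Phi^f(Lz;e^{\la_2}a)=e^{\la_1}\Phi^f(z;a).
\end{equation}
It vanishes exactly when $W^{uu}$ is linear.

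\begin{lemma}\label{smoothweak}
If $\Phi^f\ne0$, then the weak unstable bundle of $f$ is uniformly smooth along unstable leaves, and the weak stable bundle is uniformly smooth along stable leaves. The logarithms of both strong multipliers are cohomologous to $T$-invariant functions.
\end{lemma}

\begin{lemma}\label{other}
If $f$ and $g$ have the same periodic data and $\Phi^f\neq\Phi^g$, then the weak stable exponent is constant too.
\end{lemma}

These two lemmas provide what is needed to show that $T$ acts smoothly. Their proofs look for smooth functions that are forced to agree in two structures, in the spirit of the matching functions of \cite{GRH}.

Lemmas~\ref{weak}--\ref{affine} are proved in Section~4.1, and Lemmas~\ref{key} and~\ref{step} in Sections~4.2 and~4.3. Sections~4.4--4.6 treat dimension four.

\section{Proof of Theorems 1 and 2}

\subsection{Weak foliations and affine parameters}

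\begin{proof}[Proof of Lemma~\ref{weak}]
The length of the $n$-th iterate of a curve tangent to $E_{\le i}$ is $O(e^{n(\la_i+\eps)})$. So the curve lies in a coset of $V_{\le i}$.

Fix $z$ and a small $\rho$. Approximate the unit fields $X_1,\dots,X_i$ of $E_1,\dots,E_i$ by smooth fields on $W^u(z)$ and compose their flows. We get a map of $[-\rho,\rho]^i$ that in a chart is $t\mapsto\sum t_aX_a(z)$, up to an error which is a small multiple of $|t|$. As the approximation improves, the image accumulates only on $z+V_{\le i}$. Project the image linearly to this coset.

The new map, followed by the chart projection to $E_{\le i}(z)$, has degree one at the origin, and all preimages of the origin are near $t=0$. By the multiplication theorem for the degree, the map into the coset has nonzero degree at $z$. It therefore covers a ball around $z$ in the coset, of radius depending only on $\rho$. Hence short secants of the coset converge uniformly to $E_{\le i}$. So the coset is a $C^1$ manifold tangent to the H\"older bundle $E_{\le i}$.
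\end{proof}

\begin{proof}[Proof of Lemma~\ref{delta}]
First let $\Delta_\varphi=0$. For $u\in V^u$ and $w\in V^s$ put
\[
\xi(u+w)=\sum_{n\ge1}[\varphi(L^{-n}u)-\varphi(0)]-\sum_{n\ge0}[\varphi(L^n(u+w))-\varphi(L^nu)].
\]
Then $\xi\circ L-\xi=\varphi-\varphi(0)$ on $\R^d$. The increments of $\xi$ along stable leaves are $\Z^d$-periodic, and so are those along unstable leaves because $\Delta_\varphi=0$. Thus $\xi(\cdot+n)-\xi$ is constant for $n\in\Z^d$. These constants form an $L$-invariant homomorphism, which must vanish. So $\xi$ is a function on the torus.

In general, $\Delta_\varphi$ is an additive cocycle in $v$, so the hypothesis gives $\Delta_\varphi(z+v;u,w)=\Delta_\varphi(z;u,w)$ for $v\in V$. Hence $\Delta_\varphi$ is $T_V$-invariant in $z$. It therefore equals $\Delta_{\bar\varphi}$, where $\bar\varphi$ is the average of $\varphi$ over $T_V$. Apply the first case to $\varphi-\bar\varphi$.
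\end{proof}

\begin{proof}[Proof of Lemma~\ref{affine}]
By the Livshits theorem we can make the multipliers equal. The factors by which $u_j$ changes with the base point are determined by the multipliers, so they are equal too. For distinct $x,x'$ on a leaf of $W_j$, let $\rho(x,x')$ be the ratio of the increments of $u_j^g$ and $u_j^f$. It is continuous, positive and $f$-invariant. Pairs at unit distance form a compact set, so $\rho$ is bounded above and below. Thus $\dot\rho=du_j^g/du_j^f$ exists almost everywhere along $W_j$ and is bounded. This part follows \cite{GG}.

On a leaf of $W_{\le j}$, the functions $u_1^f,\dots,u_j^f$ are $C^1$ coordinates, and $W_j$ consists of coordinate lines. So $\dot\rho$ is an $L^\infty$ function on this leaf. Cover a compact piece of the leaf, with bounded overlap, by $f^{-n}$-images of unit balls. Their diameters tend to zero. Hence the mean oscillation of $\dot\rho$ on a suitable one of them tends to zero. Apply $f^n$, use bounded distortion and pass to a limit. We obtain a ball $D$ in a leaf of $W_{\le j}$ on which $\rho$ equals a constant $\rho_0$.

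For $x$ inside $D$ and $w\in V^s$, the points $f^nx$ and $f^n(x+w)$ are asymptotic. By invariance and uniform continuity at unit scale, $\rho(x+w,x')\to\rho_0$ as $x'\to x+w$. So $\rho=\rho_0$ on $D+w$ as well. Since $V^s$ is dense, $\rho\equiv\rho_0$. We absorb this constant in $u_j^g$.

The conjugacy is $C^{1+\nu}$ along $W_j$, and also along $W_{<j}$ by $(P_{j-1})$. Journ\'e's Lemma gives the last assertion.
\end{proof}

\subsection{Functions that are constant along an intermediate foliation}

\begin{proof}[Proof of Lemma~\ref{key}]
\textbf{Step 1. The common kernel is a foliation.}
Let $I$ be the set of $i\le b$ such that all functions of $\mathcal F$ are constant on horizontal lifts of $W_i$. It contains $j$. For $i\le b$ outside $I$, the set of points where some differential is nonzero on $E_i$ is open, invariant and nonempty, hence dense. The same holds for the set in (d). Choose a periodic point $q$ in all these sets. Passing to a power, assume that $q$ is fixed.

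Let $F$ be $\hat f$ followed by the translation by $-\varphi(q)$. It fixes $(q,0)$. The span of the differentials of $\mathcal F$ at $(q,0)$ is $DF$-invariant. The eigenvalues of $DF$ on $E_1,\dots,E_b$ are distinct and larger than $1$, and $DF$ is the identity on $\R^m$. So there is a finite tuple $\Psi$ of functions of $\mathcal F$ whose leafwise differential near $(q,0)$ is onto, with kernel exactly the horizontal lift of $E_I=\bigoplus_{i\in I}E_i$.

Thus $E_I$ has integral discs near $q$. Their forward images contain large integral discs through a dense set of points, and taking limits gives integral discs through every point. Each such disc is locally saturated by the foliations $W_i$, $i\in I$, so it is locally unique. Hence $E_I$ is tangent to a foliation $K$. All functions of $\mathcal F$ are constant on its horizontal lifts.

\smallskip
\textbf{Step 2. Stable holonomy preserves $K$.}
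Let $x\in W^s(q)$ and let $x^*$ be joined to $x$ by a path in $K$. We claim that for small $w\in V^s$ the point $x^*+w$ is joined to $x+w$ by a nearby path in $K$, and that $\Delta_\varphi(x;x^*-x,w)=0$. After iterating we may assume that $x$ is very close to $q$ on its local stable leaf.

Lift the path horizontally, from $\xi=(x,0)$ to a point $\xi^*$. Move $\xi$ and $\xi^*$ by $w$ along lifted stable leaves, to $\eta$ and $\eta^*$. From $\eta^*$ go back along a nearby horizontal path in $K$ to a point $\eta'$. Then $\eta'$ is close to $\eta$, and both lie over the same leaf of $W_{\le b}$. We have
\[
\Psi(F^n\xi)=\Psi(F^n\xi^*),\qquad \Psi(F^n\eta')=\Psi(F^n\eta^*).
\]
The $\tau$-coordinates of all these points are at most $C\eps n+O(1)$. The pairs $F^n\xi,F^n\eta$ and $F^n\xi^*,F^n\eta^*$ converge at an exponential rate that is bounded below in terms of $L$. Since $\eps$ is small, (b) gives
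\begin{equation}\label{close}
|\Psi(F^n\eta)-\Psi(F^n\eta')|\le \delta(w)e^{-cn},\qquad \delta(w)\to0\ \text{ as }w\to0.
\end{equation}

The points $F^n\eta$ stay near $(q,0)$. Follow the horizontal plaque of $K$ through $\eta'$ under iteration, keeping at each step the plaque near $F^n\eta$. Let $d_n$ be its distance from $F^n\eta$. While $d_n$ is small, it is comparable to the left side of \eqref{close}, and $d_{n+1}=O(d_n)$. By induction it stays small, and $d_n=O(e^{-cn})$.

On the other hand, $DF$ at $(q,0)$ has no contracting eigenvalue transverse to $K$ in the preimage of $W_{\le b}$. If $x$ is close enough to $q$, this gives $d_0=O(e^{cn/2}d_n)$. So $d_0=0$, which is the claim.

\smallskip
\textbf{Step 3. Linearity.}
Let $x^*$ lie in the local plaque of $x\in W^s(q)$. The set of $w$ for which $x^*+w$ lies in the local plaque of $x+w$ is closed, and it is open by Step 2. So it is all of $V^s$. Likewise $\Delta_\varphi(x;x^*-x,w)$ is locally constant in $w$, hence zero. Since $W^s(q)$ is dense, both conclusions hold for every $x$.

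Stable holonomies from an unstable leaf to itself form a dense group of translations. So $K$ is invariant under all translations of the leaf. Its leaves are therefore cosets of a path connected subgroup, that is, of a subspace $V$. This subspace is invariant and has the required properties.
\end{proof}

\subsection{The inductive step}

\begin{proof}[Proof of Lemma~\ref{step}]
Call a polynomial in the normal coordinates \emph{admissible} if its weight is at most $\la_j$. By $(P_{j-1})$,
\begin{equation}\label{psi}
\psi^{fz}\circ f=a_j(z)\psi^z+(\text{admissible polynomial in }u_1,\dots,u_{j-1}).
\end{equation}
A change of base point has an effect of the same form. The statement $(P_j)$ says that every $\psi^z$ is admissible. In each of two cases we construct a family for Lemma~\ref{key}.

\smallskip
\textbf{Case 1.} \emph{The function $\psi$ is not constant on some leaf of $W_{\ge j}$.}

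For $v\in V_{>j}$ let $z_v$ be the point of $W_{\ge j}(z)$ in $z+v+V_{<j}$. Take $\varphi=\log a_j$ and $b=j$. Let $\mathcal F$ consist of the multiples of
\[
\Psi_v(z,\tau)=e^{-\tau}\psi^z(z_v).
\]
By \eqref{psi}, $\Psi_{Lv}\circ\hat f=\Psi_v$. On a coset $D$ of $V_{\le j}$, Lemma~\ref{affine} shows that $\psi$ is a $C^1$ function $\psi_D$ of $u_{<j}=(u_1,\dots,u_{j-1})$. On horizontal lifts of $D$, the function $\Psi_v$ is a constant multiple of $(\psi_{D+v}-\psi_D)(u_{<j})$. This gives (b) and (c). Some $\Psi_v$ is nonzero, which gives (d).

\smallskip
\textbf{Case 2.} \emph{The function $\psi$ is constant on the leaves of $W_{\ge j}$.}

Now $\psi$ is a $C^1$ function of $u_{<j}$ on each unstable leaf. Let $l<j$ be the largest index such that $\psi$ is not admissible on some leaf of $W_{\ge l}$. Put $t=u_l$. On $W_{\ge l}(z)$ we can write
\[
\psi^z=\sum_\alpha G^z_\alpha(t)\,u^\alpha,
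\]
where $u^\alpha$ runs over admissible monomials in $u_{l+1},\dots,u_{j-1}$.

We first show that, modulo admissible polynomials, only $\alpha=0$ occurs. Let $\kappa$ be the least number such that, for all $z$, only terms with $\alpha\cdot\la\le\kappa$ occur modulo admissible polynomials. This property is preserved by normal coordinate changes. Suppose $\kappa>0$. Then $\kappa>\la_l$.

In the unit box at $z$, take a segment parallel to the $t$-axis, of length $e^{-n(\la_l+C\eps)}$ and with center $x$. In the coordinates at $f^nx$, its image satisfies $|t|\le1$ and $|u_i|=O(e^{n(\la_i-\la_l+C\eps)})$ for $i>l$. Pull back the expansion of $\psi^{f^nx}$ using \eqref{psi}. We find that on the segment $\psi^z$ is within
\begin{equation}\label{gain}
O\bigl(e^{-n(\la_j-\kappa+\la_l-C\eps)}\bigr)
\end{equation}
of a polynomial in $t$ of degree at most $N=\lfloor\la_j/\la_l\rfloor$. Using finitely many parallel segments, we get the same bound for each $G^z_\alpha$.

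The coefficients with $\alpha\cdot\la=\kappa$ transform among themselves modulo polynomials. Under $f^n$ the variable $t$ is stretched by $e^{n(\la_l\pm C\eps)}$, and their values are multiplied by a matrix of norm $O(e^{n(\la_j-\kappa+C\eps)})$. By \eqref{gain}, on any fixed interval their distance from polynomials of degree $N$ tends to zero, uniformly in $z$. So they are such polynomials. The coefficient of $t^i$ with $i\la_l>\la_j-\kappa$ is bounded and is contracted by $f^n$, so it vanishes. Thus these terms are admissible, contrary to the choice of $\kappa$.

We are left with one function $G^z(t)$, defined modulo polynomials of degree $N$. It is not trivial for all $z$. The contraction argument just used shows that $G^z$ is trivial whenever it is a polynomial.

Take $\varphi=(\log a_l,\log a_j)$ and $b=k$. Let $\mathcal F$ consist of the functions
\[
\Psi_\chi(z,\sigma,\tau)=e^{-\tau}\int G^z(e^\sigma t)\chi(t)\,dt,
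\]
where $\chi$ is smooth, compactly supported and orthogonal to polynomials of degree $N$. These functions are $\hat f$-invariant and constant on horizontal lifts of $W_{>l}$. They are $C^1$ on unstable leaves because $\psi$ is. So (a)--(c) hold.

If (d) fails, take a nontrivial $G=G^z$. For every $t_0$, some nontrivial combination of $(t-t_0)G'$ and $G$ is a polynomial. Then $G$ is analytic away from $t_0$, hence everywhere. Comparing Taylor coefficients at $t_0$ shows that $G$ is a polynomial, a contradiction.

\smallskip
\textbf{Conclusion.} In both cases Lemma~\ref{key} gives a subspace $V$. Since $x_j$ varies along $W_j$, it contains $V_j$. By Lemma~\ref{delta} we may rescale the coordinates so that $\varphi$ is $T_V$-invariant. Then $\tau$ is constant on horizontal lifts of cosets of $V$, and the functions of $\mathcal F$ are $T_V$-invariant.

In particular $a_j$ is constant along $W_j$. So the $n$-th iterate of a unit arc of $W_j(z)$ has length comparable to $a_j(z)\cdots a_j(f^{n-1}z)$. On the other hand $x_j$ is monotone along $W_j$, and its increments on unit arcs are bounded above and below. So this length is comparable to $e^{n\la_j}$. By the Livshits theorem, $\log a_j$ is cohomologous to $\la_j$.

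Finally suppose that $V_j$ is dense, so that $T_V=\T^d$. In Case 1, $\psi^z(z_v)$ does not depend on $z$. It is then additive in $v$, hence linear, and $L$ multiplies it by $e^{\la_j}$. No such nonzero functional exists on $V_{>j}$. In Case 2, $G$ is translation invariant modulo polynomials of degree $N$, so it is a polynomial. Both cases lead to a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{t1}.

\subsection{Two approximation results}

From now on $d=4$. We use interpolation in the following form. If a function on a ball is $O(\delta)$ and its $C^R$ norms are $O_R(M)$ for all $R$, where $M\ge\delta$, then its $C^R$ norms are $O_{R,\eta}(\delta^{1-\eta}M^\eta)$ for every $\eta>0$. Consequently, a function is smooth if for all small $t$ it is within $O(t^a)$ of a function with $C^R$ norms $O_R(t^{-A})$, where $a,A>0$ are fixed.

\begin{claim}\label{base}
Let $\chi$ be a function on an unstable leaf that is constant along $V_1$. Suppose that on every unit ball $\chi\circ f^{-n}$ is within $O(e^{-n\theta})$ of a function with $C^R$ norms $O_R(e^{An})$, where $\theta>\la_2+\eps$. Then $\chi$ is $C^1$, with bounds depending only on these constants.

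If $\chi$ is not constant, then $E_1$ is uniformly smooth along all unstable leaves. In that case the affine parameter on $W^{uu}(z)$, as a function of the increment of $x_2$, depends only on $z$ modulo $T$, and $\log a_2$ is cohomologous to a $T$-invariant function.
\end{claim}

\begin{proof}
Let $\chi_n$ be the approximation on the unit ball at $f^nx$. By interpolation, $\chi_{n+1}-\chi_n\circ f^{-1}$ is $O(e^{-n\theta'})$ in every $C^R$, with $\theta'>\la_2+\eps$. So the differentials of $\chi_n\circ f^n$ converge, and $\chi$ is $C^1$.

Choose $x$ with $d\chi(x)\ne0$ and with dense forward orbit. Divide $d\chi_n$ by the norm of $d(\chi\circ f^{-n})$ at $f^nx$, and call the result $\omega_n$. The form $d(\chi\circ f^{-n})$ annihilates $E_1$, and its norm has bounded distortion on the ball. Hence $\omega_n$ is bounded above and below, and $\omega_n|_{E_1}\to0$.

Up to an exponentially small error, $\omega_{n+1}$ is a bounded multiple of $(f^{-1})^*\omega_n$. For large $R$, the chain rule and interpolation give
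\[
\|D^R\omega_{n+1}\|\le\tfrac12\|D^R\omega_n\|+O_R(1).
\]
Limits of the $\omega_n$ are therefore uniformly smooth forms with kernel $E_1$. They exist near every point.

Now the holonomy of $W_1$ between strong unstable leaves is uniformly smooth. It commutes with $f$, so backward iteration shows that it is affine. Thus the affine parameter $\xi^z$, as a function of $x_2$, is invariant under $V_1$ and hence under $T$. Forward iteration gives the usual formula
\[
\frac{d\xi^{z+w}}{d\xi^z}=\mathrm{const}\cdot\exp\bigl(-\Delta_{\log a_2}(z;v,w)\bigr)\quad\text{at the point }z+v.
\]
The left side does not depend on $x_1(v)$, so Lemma~\ref{delta} applies with $V=V_1$.
\end{proof}

The second result says that cross-ratios cancel the leading nonsmooth term of a holonomy. Let $\mathcal L$ be a foliation with uniformly smooth leaves. Let $\mathcal C$ be a one dimensional foliation, transverse to $\mathcal L$ and jointly integrable with it, whose leaves carry uniformly $C^{1+\nu}$ affine parameters. Let $z_s$ be the point of $\mathcal C(z)$ with parameter $s$. For $x$ in the unit ball of $\mathcal L(z)$ put $x_s=\mathcal C(x)\cap\mathcal L(z_s)$.

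\begin{claim}\label{cross}
Suppose that, up to a factor depending on $x$, the derivative in $s$ of the affine parameter of $x_s$ is
\[
\exp\bigl(\beta(z_s,x_s)+S(x,x_s)-S(z,z_s)\bigr).
\]
Here $\beta$ is H\"older and uniformly smooth along $\mathcal L$, and $S$ is uniformly $C^{1+\nu}$ along $\mathcal C$ and vanishes on the diagonal. Let $s_1,\dots,s_4=O(t)$ have mutual distances comparable to $t$. Then the cross-ratio of $x_{s_1},\dots,x_{s_4}$ is within $O(t^{1+c})$ of a uniformly smooth function of $x$.
\end{claim}

\begin{proof}
Extend $\beta(z_s,\cdot)$ off its leaf to a smooth function $\beta_s$, constant along a fixed smooth transverse foliation. By interpolation, $\beta_s-\beta_0=O(t^c)$ in $C^1$. In a chart, $x_s=x+sY(x)+O(t^{1+\nu})$ for a bounded field $Y$. Hence the exponent is
\[
\beta_0(x)+b_s(x)+s\,Q(x)+O(t^{1+c}),
\]
where $Q$ is bounded, and $b_s=\beta_s-\beta_0-S(z,z_s)$ is uniformly smooth in $x$ and is $O(t^c)$.

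Put $p(s)=\int_0^se^{b_\sigma(x)}d\sigma=s+O(t^{1+c})$. The cross-ratio of the $p(s_i)$ is uniformly smooth in $x$. The affine parameter is proportional to $p/(1-Qp/2)$, up to a relative error $O(t^{1+c})$ in its derivative. M\"obius maps preserve cross-ratios, and the claim follows.
\end{proof}

\subsection{A nonlinear strong foliation makes the weak bundles smooth}

\begin{proof}[Proof of Lemma~\ref{smoothweak}]
Write $\Phi=\Phi^f$.

\smallskip
\textbf{Step 1. Extending $u_1$.}
On $W^{cu}(z)=z+V^u+V_1^s$ define $U^z$ by extending $u_1^z$ to be constant along $V_1^s$. Since $\Phi$ is $T$-invariant, $U^z$ is a normal coordinate on every unstable leaf in $W^{cu}(z)$. So it is uniformly smooth on these leaves.

Fix a noninteger $r>1$ with $\la_2/\la_1-\frac12<r<\la_2/\la_1$. The weak stable curves are uniformly $C^r$ \cite{HPS}. We claim that there are uniformly smooth functions $\tilde u^z$, defined in a neighborhood of $z$, with
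\begin{equation}\label{ext}
|U^z-\tilde u^z|=O\bigl(\operatorname{dist}(\cdot,W^u(z))^r\bigr)\quad\text{on }W^{cu}(z).
\end{equation}

Take a smooth function $s$ that vanishes on the local leaf $W^u(z)$ and has nonzero derivative along $W^{ws}$. Suppose that $U^z-\tilde u=O(|s|^m)$ for an integer $m<r$. This holds for $m=1$ if $\tilde u$ extends $u_1^z$. On the weak stable curve through $x\in W^u(z)$, Taylor's formula gives
\[
U^z-\tilde u=E(x)s^m+O(|s|^{\min(m+1,r)}).
\]
Unstable holonomy between weak stable curves is bi-Lipschitz. So on a nearby unstable leaf of $W^{cu}(z)$, the function $s$ is comparable to a constant $t$. By interpolation, $(U^z-\tilde u)/s^m$ has $C^R$ norms $O_R(t^{-m-1})$ on this leaf. It is bounded, so its $C^1$ norm is $O(t^{-\eta})$ for every $\eta>0$. Transported smoothly to $W^u(z)$, it approximates $E$ to within a positive power of $t$.

Hence $E$ is uniformly smooth. Extend it smoothly and replace $\tilde u$ by $\tilde u+Es^m$. Finitely many such steps give \eqref{ext}.

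\smallskip
\textbf{Step 2. The unstable side.}
For $w\in V^s$ consider the function
\[
\chi(x)=u_1^{z+w}(x+w)-u_1^z(x),\qquad x\in W^u(z).
\]
It is constant along $V_1$ by \eqref{phi}. It is nonconstant for some $z$ and $w$. Otherwise $\Phi(z;a)$ would not depend on $z$, so it would be linear in $a$, and \eqref{scale} would give $\Phi=0$.

Let $y\in W^u(f^nz)$ and let $x$ range over the unit ball at $y$. Let $x'$ be the point of $W^{ss}(x)$ in $x+L^nw+V_1^s$, and define $y'$ likewise. By $T$-invariance of $\Phi$, up to an additive constant,
\[
\chi(f^{-n}x)=e^{-n\la_1}\bigl(U^{y'}(x')-u_1^y(x)\bigr).
\]
The preimages under $f^n$ of $x$, $x'$ and $x+(y'-y)$ are at bounded distance from each other. Therefore
\[
\operatorname{dist}(x,x')=O(e^{-n(\la_2-\eps)}),\qquad \operatorname{dist}(x',W^u(y'))=O(e^{-n(\la_1-\eps)}).
\]
By \eqref{ext} we may replace $U^{y'}(x')$ by the smooth function $\tilde u^{y'}(x)$. The resulting error in $\chi\circ f^{-n}$ is $O(e^{-n(\la_2+\la_1/2-C\eps)})$.

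Claim~\ref{base} now proves the unstable half of the lemma. It also shows that these functions $\chi$ are uniformly Lipschitz for bounded $w$.

The cosets $W^{cs}$ of $V^s+V_1$ are now subfoliated by two transverse foliations with uniformly smooth leaves. Applying Journ\'e's Lemma to local graphs, we see that they are uniformly smooth. For the same reason $x_1$ is uniformly smooth on them.

\smallskip
\textbf{Step 3. The stable side.}
By Claim~\ref{base} for $f^{-1}$, it suffices to find a nonconstant function on a stable leaf that is constant along $V_1^s$ and has the required approximations.

\emph{Suppose that $\log a_2$ is not cohomologous to a constant.} Fix four increments of $x_2$, and let $\chi(y)$ be the cross-ratio of the corresponding points of $W^{uu}(y)$. This function is $T$-invariant by Step 2. For some choice it is nonconstant on a stable leaf. Otherwise the changes of parameter $\xi^z\mapsto\xi^{z+w}$ would be M\"obius homeomorphisms of $\R$, hence affine, and $\Delta_{\log a_2}$ would vanish.

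Apply Claim~\ref{cross} with $\mathcal L=W^{cs}$ and $\mathcal C=W^{uu}$. The functions $\beta$ and $S$ are the logarithms of the invariant parallel transports of the line bundle $T\T^4/TW^{cs}$ along these two foliations.

Along $W^{cs}$ the transport is smooth along $W^s$ and along $W_1$, and the two transports commute by Step 2. So $\beta$ is uniformly smooth. Next, $E_1$ is smooth along unstable leaves, and $f^{-1}$ contracts hyperplanes containing $E_1$ towards $TW^{cs}$ at rate at least $\la_1+\la_2-C\eps$. By the $C^r$ section theorem \cite{HPS}, $TW^{cs}$ is $C^{1+\nu}$ along unstable leaves. So $S$ is $C^{1+\nu}$.

After $n$ backward iterates the four points are at distance $t=O(e^{-n(\la_2-\eps)})$. The error $O(t^{1+c})$ of Claim~\ref{cross} is small enough for Claim~\ref{base}.

\emph{Suppose that $\log a_2$ is cohomologous to a constant.} Then $x_2$ is an affine parameter on $W^{uu}$, since all holonomies preserve the affine parameters and so do all translations, by density. Put
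\[
\chi(y)=\Phi(y;2a)-2\Phi(y;a).
\]
For some $a$ this is nonconstant on a stable leaf. Otherwise $\Phi(z+w;a)-\Phi(z;a)$ would be linear in $a$. By \eqref{scale} it is $O(|a|^{\la_1/\la_2})$ for large $a$, so it would vanish, which was excluded in Step 2.

Put $t=e^{-n\la_2}|a|$. Let $y_i\in W^{uu}(y)$, $i=0,1,2$, have $x_2$-increment $ie^{-n\la_2}a$. By \eqref{phi} and \eqref{scale},
\[
\chi(f^ny)=-e^{n\la_1}\bigl(x_1(y_2)-2x_1(y_1)+x_1(y_0)\bigr).
\]
As $y$ ranges over a unit ball of $W^{cs}$, each $y_i$ stays in one leaf of $W^{cs}$. Extend $x_1$ from that leaf to a smooth function $\tilde x_i$, constant along a fixed smooth transverse line field.

By the Lipschitz bound of Step 2, $\tilde x_2-\tilde x_1$ is constant up to $O(t)$. Its differential is therefore $O(t^{1-\eta})$. In a chart, $y_i=y+iY(y)+O(t^2)$ with $Y=O(t)$. Consequently
\[
x_1(y_2)-2x_1(y_1)+x_1(y_0)=(\tilde x_2-2\tilde x_1+\tilde x_0)(y)+O(t^{2-\eta}).
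\]
So Claim~\ref{base} applies to $f^{-1}$ with any $\theta<2\la_2-\la_1$.
\end{proof}

\subsection{The skew product structure}

\begin{proof}[Proof of Lemma~\ref{other}]
One of $\Phi^f,\Phi^g$ is nonzero. By Lemma~\ref{smoothweak} and the Livshits theorem, the strong multipliers of both maps can be taken $T$-invariant. By Lemma~\ref{affine} for the inverses, $f$ and $g$ have the same affine parameters on $W^{ws}$.

For $w_1,\dots,w_4\in V_1^s$ let $\chi(x)$ be the cross-ratio of the points $x+w_i$. Suppose that all such functions are constant along $V_1$. Then the holonomy along $V_1$ is affine on weak stable curves. So the temporal distance of the weak stable multiplier vanishes on each periodic coset of $T$. By Lemma~\ref{delta} on that coset, the weak stable exponent is constant there. Growth of arcs shows that it equals $-\la_1$, and we are done.

It remains to exclude that some $\chi$ is nonconstant along $V_1$. Let $F$ be either $f$ or $g$, and put $\varphi=\log|\det DF|$, which is smooth. For $w\in V_1^s$ the other three multipliers do not contribute to $\Delta_\varphi$. Hence the derivative of the unstable holonomy between weak stable curves, in affine parameters, is proportional to $e^{\Delta_\varphi}$.

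Split the series for $\Delta_\varphi$ into negative and nonnegative times. This gives the hypothesis of Claim~\ref{cross} with $\mathcal L=W^u$ and $\mathcal C=W^{ws}$. So on unit balls $\chi\circ F^{-n}$ is within $O(e^{-n(\la_1+c)})$ of a uniformly smooth function $\chi_n$. By interpolation, $\chi_{n+1}-\chi_n\circ F^{-1}$ obeys the same bound in every $C^R$, with a smaller $c$.

In normal coordinates, composing a smooth function with $F^{-m}$ leaves a constant, a multiple of $e^{-m\la_1}u_1$, and a remainder $O(e^{-m(\la_1+c)})$. Summing the telescoping series, we obtain on the unit ball at $F^nx$
\[
e^{n\la_1}\bigl(\chi\circ F^{-n}-\chi(x)\bigr)=\kappa(x)\,u_1^{F,F^nx}+o(1),
\]
where $\kappa$ is continuous. Restricting to $V_1$ shows that $\kappa=\partial\chi/\partial x_1$. In particular $\kappa$ is the same for $f$ and $g$. Choose $x$ with $\kappa(x)\neq0$ and with dense forward orbit. Then $u_1^{f,z}=u_1^{g,z}$ for all $z$, so $\Phi^f=\Phi^g$, a contradiction.
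\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}]
If $(P_1)$ holds for $f,g$ and for their inverses, then Lemma~\ref{affine} with $j=2$ and Journ\'e's Lemma show that $h$ is $C^{1+\nu}$.

Otherwise, reversing time if necessary, $(P_1)$ fails. By Lemma~\ref{step} the weak unstable exponent is constant, and $\Phi^f\ne\Phi^g$. By Lemma~\ref{other} the weak stable exponent is constant too. Say $\Phi^g\neq0$.

By Lemma~\ref{smoothweak}, all four one dimensional foliations of $g$ have uniformly smooth leaves. Translations by $T$ preserve the weak foliations. They preserve the strong ones by \eqref{phi} and its stable analogue. They are affine on weak leaves by \eqref{phi}, and on strong leaves by Claim~\ref{base}.

Apply Journ\'e's Lemma inside unstable leaves, inside stable leaves, and then globally. It shows that every translation by $T$ is smooth for $g$. A continuous action of a Lie group by diffeomorphisms is smooth \cite{MZ}. So $g$ is a de la Llave skew product.

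Now let $g$ be any narrow de la Llave skew product, with projection $\pi$ and base map $g_0$, and let $f$ have the same periodic data. The weak exponents are $\pm\la_1$. The proof of Lemma~\ref{affine} with $j=2$ applies with $u_2^g$ replaced by the affine parameter on unstable leaves of $g_0$. It shows that $\pi\circ h$ is affine along the strong unstable leaves of $f$, and likewise along the strong stable leaves. It is constant along the weak leaves. By Journ\'e's Lemma it is a $C^1$ submersion, so the center foliation of $f$ is $C^1$.

For the converse we use de la Llave's deformation. Let $0\ne v\in V_1$ have eigenvalue $\mu$, and let $p$ be a smooth function on the base. The map $g'(z)=g(z)+p(\pi z)v$ is narrow and has the periodic data of $g$. It is conjugate to $g$ by
\[
z\mapsto z+\Psi(\pi z)v,\qquad \Psi=-\sum_{n\ge0}\mu^{-n-1}p\circ g_0^n.
\]
Take a point $x\ne q$ homoclinic to a fixed point $q$ of $g_0$. Choose an arbitrarily small $p$ that is nonzero at $x$ and vanishes on the rest of the closure of its orbit. Then $\Psi(q)=0$ and $|\Psi(g_0^{-n}x)|=\mathrm{const}\cdot e^{-n\la_1}$ with a nonzero constant. But $\operatorname{dist}(g_0^{-n}x,q)=O(e^{-n(\la_2-\eps)})$. So the conjugacy is not Lipschitz.
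\end{proof}

The Corollary follows. Indeed, if $f$ has the periodic data of a skew product $g$, then its conjugacies to $g$ and to $g'$ cannot both be $C^1$ diffeomorphisms.

\subsection{Final remarks}

Simplicity of the spectrum is essential in Lemma~\ref{affine}. Narrowness is used throughout: it provides the weak foliations, the normal forms and the estimate \eqref{close}. We do not treat complex or repeated eigenvalues, or Anosov diffeomorphisms without a dominated splitting into lines.

For $d>4$, Theorem~\ref{t1} gives a necessary condition for failure of rigidity, and we do not claim that it is sufficient. Already in dimension four, Lemma~\ref{other} shows that a single constant exponent does not produce failure of $C^1$ rigidity. It would be interesting to know whether every exception in higher dimension has the periodic data of a skew product with a smooth torus action.

\begin{thebibliography}{GRH}

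\bibitem[DG]{DG} J. DeWitt, A. Gogolev, \emph{Dominated splitting from constant periodic data and global rigidity of Anosov automorphisms}, Geom. Funct. Anal. 34 (2024), 1370--1398.

\bibitem[G1]{G1} A. Gogolev, \emph{Smooth conjugacy of Anosov diffeomorphisms on higher dimensional tori}, J. Mod. Dyn. 2 (2008); arXiv:0804.3901.

\bibitem[G2]{G2} A. Gogolev, \emph{Bootstrap for local rigidity of Anosov automorphisms on the 3-torus}, Comm. Math. Phys. 352 (2017); arXiv:1407.7771.

\bibitem[GG]{GG} A. Gogolev, M. Guysinsky, \emph{$C^1$-differentiable conjugacy of Anosov diffeomorphisms on three dimensional torus}, Discrete Contin. Dyn. Syst. 22 (2008); arXiv:0802.1720.

\bibitem[GKS]{GKS} A. Gogolev, B. Kalinin, V. Sadovskaya, \emph{Local rigidity for Anosov automorphisms}, Math. Res. Lett. 18 (2011).

\bibitem[GL]{GL} A. Gogolev, M. Leguil, \emph{Deformation and perturbative rigidity near de la Llave examples}, arXiv:2601.08593.

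\bibitem[GRH]{GRH} A. Gogolev, F. Rodriguez Hertz, \emph{Smooth rigidity for very non-algebraic Anosov diffeomorphisms of codimension one}, arXiv:2105.10539.

\bibitem[GK]{GK} M. Guysinsky, A. Katok, \emph{Normal forms and invariant geometric structures for dynamical systems with invariant contracting foliations}, Math. Res. Lett. 5 (1998).

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh, M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[J]{J} J.-L. Journ\'e, \emph{A regularity lemma for functions of several variables}, Rev. Mat. Iberoamericana 4 (1988).

\bibitem[KS]{KS} B. Kalinin, V. Sadovskaya, \emph{Normal forms on contracting foliations: smoothness and homogeneous structure}, Geom. Dedicata 183 (2016).

\bibitem[KSW]{KSW} B. Kalinin, V. Sadovskaya, Z. J. Wang, \emph{Global smooth rigidity for toral automorphisms}, arXiv:2407.13877.

\bibitem[KK]{KK} A. Katok, A. Kononenko, \emph{Cocycles' stability for partially hyperbolic systems}, Math. Res. Lett. 3 (1996).

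\bibitem[L]{L} R. de la Llave, \emph{Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems}, Comm. Math. Phys. 150 (1992), 289--320.

\bibitem[LMM]{LMM} R. de la Llave, J. M. Marco, R. Moriy\'on, \emph{Invariants for smooth conjugacy of hyperbolic dynamical systems}, I--IV, Comm. Math. Phys. (1987--1988).

\bibitem[MP]{MP} J. Marshall Reber, S. Pavez-Molina, \emph{Local smooth rigidity of Anosov diffeomorphisms in $\T^3$}, arXiv:2603.29155.

\bibitem[MZ]{MZ} D. Montgomery, L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem[W]{W} Z. J. Wang, \emph{Global periodic-data rigidity for irreducible toral automorphisms}, arXiv:2606.29603.

\end{thebibliography}
\end{document}
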